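\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\qfrak}{\mathfrak{q}}
\newcommand{\pD}{{}^{p}\!D^{\leq 0}}
\newcommand{\pH}{{}^{p}\mathcal{H}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}

\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}

\title[Locally acyclic implies universally locally acyclic]{Locally acyclic implies universally locally acyclic for morphisms of finite type over any base}
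\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a locally acyclic morphism of schemes is universally locally acyclic whenever it is locally of finite type, for finite coefficients of order invertible on the base. The same is true of local acyclicity relative to a complex that is constructible on each geometric fibre. This answers a question of M.~Artin, which Gabber had answered over Noetherian bases. We also show that it suffices to test the Milnor fibres over generic points, and that nearby cycles over an absolutely integrally closed local domain commute with base change exactly when they are constructible. Finally, we construct a locally acyclic morphism to the complex affine plane that is not universally locally acyclic, so the finite type hypothesis cannot be omitted.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

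Fix an integer $n \geq 2$ and put $\Lambda = \ZZ/n$. All schemes will be schemes over $\ZZ[1/n]$. Let $f : X \to S$ be a morphism and let $K$ be a bounded below complex of \'etale sheaves of $\Lambda$-modules on $X$. Take a geometric point $x$ of $X$ with image $s$ in $S$, and let $t$ be the spectrum of an algebraic closure of the residue field at a point of the strict localization $S_{(s)}$. The scheme $X_{(x)} \times_{S_{(s)}} t$ is called a \textbf{Milnor fibre} of $f$. The complex $K$ is \textbf{locally acyclic} over $S$ if the restriction map
\begin{equation} \label{eq:milnor}
K_x \longrightarrow R\Gamma(X_{(x)} \times_{S_{(s)}} t,\, K)
\end{equation}
is an isomorphism for all $x$ and $t$. It is \textbf{universally locally acyclic} (ULA) if this remains true after every base change $S' \to S$. The morphism $f$ is said to have either property if the constant sheaf $\Lambda$ has it. See \cite[Expos\'e XV]{sga4} and \cite[2.12]{deligne}.

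The universal notion is the one with a good formalism. For example, for constructible complexes of finite tor-dimension it amounts to a dualizability condition, by work of Lu and Zheng extended by Hansen and Scholze \cite[Theorem 1.6]{hansen-scholze}. M.~Artin asked whether local acyclicity already implies universal local acyclicity, see the introduction of \cite{lu-zheng}. The strongest earlier result that we know of is due to Gabber: the answer is yes if $S$ is Noetherian, $f$ is of finite type and $K$ is constructible \cite[Corollary 6.6]{lu-zheng}.

Gabber's proof first modifies $S$ so that nearby cycles become constructible and compatible with base change, using a theorem of Orgogozo \cite{orgogozo}. It then tests on specializations of codimension at most one. This relies on a Noetherian scheme containing many curves. In general a base can have very few points and still have large modifications. In Section \ref{sec:counterexamples} we will meet a normal local scheme with two points and algebraically closed function field, over which nearby cycles do not commute with base change.

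In this article we remove all hypotheses on the base. We prove that if $f$ is locally of finite type and $K$ is constructible on each geometric fibre, then $K$ is ULA as soon as it is locally acyclic (Theorem \ref{thm:main}). In particular, every locally acyclic morphism that is locally of finite type is universally locally acyclic. In fact we only need \eqref{eq:milnor} to be an isomorphism when $t$ lies over a generic point of $S_{(s)}$. We have not found this refinement in the literature, even for Noetherian $S$. It implies that $K$ is ULA whenever its vanishing cycles are zero.

These statements are deduced from a result on nearby cycles. Let $S$ be a normal integral scheme with algebraically closed function field, let $X$ be locally of finite type over $S$, and let $M$ be a constructible complex on the generic fibre $j : X_\eta \to X$. If $S$ is the spectrum of a valuation ring, then $Rj_*M$ is always ULA \cite[Theorem 1.7]{hansen-scholze}. For general $S$ we show that $Rj_*M$ is ULA if and only if its fibres are constructible (Theorem \ref{thm:extension-ULA}).

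Our use of closed points is in the spirit of an argument from topos theory. Hemelaer showed that over a Jacobson topological space, every essential geometric morphism is locally connected \cite[Lemma 3.2 and Theorem 3.3]{hemelaer}. There too, a condition that is not stable under base change turns out to imply one that is. His argument has two steps. A Beck--Chevalley isomorphism for tidy morphisms carries the hypothesis to the fibres over closed points, and the Jacobson property spreads the conclusion from these fibres to the whole base.

Our base $S$ need not be Jacobson, but the fibres of a modification of $S$ are, and it is there that we test at closed points. What reaches the closed points is only a surjectivity statement in the top perverse degree (Proposition \ref{prop:stability}). The Jacobson property turns this into constancy along the whole fibre for one simple perverse constituent of $M$ (Lemma \ref{lmm:jacobson}). We can then remove that constituent and repeat.

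In the last section we return to Artin's question without finiteness assumptions. Here the answer is negative: there is a locally acyclic morphism $X \to \Aff^2_\CC$ that is not universally locally acyclic. We also show that the hypothesis on the fibres of $K$ is needed. We do not treat infinite Noetherian coefficient rings, which are allowed in \cite{lu-zheng}.

\section{Background on local acyclicity}

All complexes are bounded below. A complex is \textbf{constructible} if locally it is bounded with constructible cohomology sheaves. It is \textbf{fibrewise constructible} if its restriction to every geometric fibre is constructible. Our results apply to any finite coefficient ring killed by $n$, because forgetting the module structure affects neither constructibility nor the map \eqref{eq:milnor}. Base change to a scheme $T$ or to a ring $B$ is denoted by a subscript, as in $X_T$ or $K_B$.

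Both local acyclicity and the ULA property are local on $X$ and $S$. They satisfy two-out-of-three in distinguished triangles, and they are preserved and reflected by direct image along closed immersions. So when $f$ is locally of finite type, we can always reduce to the case where $S$ is affine and $X = \Aff^d_S$. This reduction preserves fibrewise constructibility, even if $f$ is not of finite presentation.

\begin{definition}
A scheme or ring is \textbf{aic} (absolutely integrally closed) if it is integral and normal, with algebraically closed function field. Let $S$ be an aic scheme with generic point $\eta$, let $X$ be an $S$-scheme and write $j : X_\eta \to X$. For a complex $M$ on $X_\eta$ we put
\begin{equation*}
J_S(M) = Rj_*M.
\end{equation*}
A complex $K$ on $X$ is \textbf{saturated} if $K \to J_S(K_\eta)$ is an isomorphism. If $S = \Spec A$ is local with residue field $k$, then the \textbf{nearby cycles} of $M$ are
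\begin{equation*}
\Psi_A(M) = J_A(M)|_{X_k}.
\end{equation*}
\end{definition}

The local rings of an aic scheme are strictly henselian, with algebraically closed residue fields. If $R \subseteq R'$ is an integral extension and $B$ is an aic ring, then every homomorphism $R \to B$ extends to $R'$. Indeed, it extends to a homomorphism $R' \to \Frac B$ because this field is algebraically closed, and the image is integral over $B$.

\begin{lemma} \label{lmm:saturated}
Let $K$ be a complex on a scheme $X$ over an arbitrary scheme $S$.
\begin{enumerate}
\item Let $B$ be an aic local ring with an integral morphism $\Spec B \to S_{(s)}$, and put $t = \Spec(\Frac B)$. Then the maps \eqref{eq:milnor}, for this $t$ and for $x$ over $s$, are the stalks of $K_B \to J_B(K_t)$ along the closed fibre. Every $t$ in \eqref{eq:milnor} arises from such a ring $B$.
\item If $K$ is ULA, then $K_T$ is saturated for every aic $S$-scheme $T$.
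\item If $K_B$ is saturated for every aic local ring $B$ over $S$, then $K$ is ULA.
\end{enumerate}
\end{lemma}
\begin{proof}
Strict localization commutes with integral base change, so $X_{(x)} \times_{S_{(s)}} \Spec B$ is the strict localization of $X_B$ at the point determined by $x$. Its generic fibre is the Milnor fibre. Given $t$, let $B$ be the integral closure of $\Ocal(S_{(s)})$ in the field of $t$. It is local, because it is a domain that is integral over a henselian local ring. This proves (1). For (2), apply (1) to the local rings of $T$. For (3), apply (1) to each base change of $K$.
\end{proof}

We will use the following results of Hansen and Scholze. As they explain, (1) builds on work of Deligne, Gabber, Huber and others.

\begin{theorem}[{See \cite{hansen-scholze}}] \label{thm:HS}
Let $\ell$ be a prime dividing $n$, let $S$ be quasi-compact and quasi-separated, and let $X = \Aff^d_S$. All complexes below have coefficients in $\FF_\ell$.
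\begin{enumerate}
\item If $S$ is the spectrum of an aic valuation ring and $M$ is constructible on $X_\eta$, then $J_S(M)$ is constructible and ULA.
\item If $S$ is the spectrum of a filtered colimit of rings $B_i$, then every constructible ULA complex on $X$ is the pullback of a constructible ULA complex on some $\Aff^d_{B_i}$.
\item The constructible complexes on $X$ carry a \textbf{relative perverse t-structure}, for which a complex lies in degrees $\leq 0$ (resp.\ $\geq 0$) if and only if all its geometric fibres lie in perverse degrees $\leq 0$ (resp.\ $\geq 0$). Its truncation functors preserve ULA complexes.
\end{enumerate}
\end{theorem}

These are Theorem 1.7, Proposition 1.8, and Theorems 1.1 and 1.9 of \cite{hansen-scholze}, respectively. The definition of ULA used there agrees with ours by \cite[Theorem 1.6]{hansen-scholze}. A special case of (1) is Deligne's theorem that every constructible complex over an algebraically closed field is ULA \cite[2.16]{deligne}.

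\begin{definition}
Let $A$ be an aic ring. A \textbf{model} of $A$ is a morphism $\pi : T \to \Spec A$, where $T$ is the normalization of an integral scheme $T_0$ that is proper and birational over $\Spec A$.
\end{definition}

A model is an aic scheme with the same function field as $A$, and finitely many models are always dominated by a common one. Since $T \to T_0$ is integral and surjective, we have the following properties.
\begin{enumerate}
\item[(M1)] For any $A$-scheme $X$, direct image along $X_T \to X$ commutes with base change \cite[VIII 5.6 and XII 5.1]{sga4}. We denote this functor by $R\pi_*$ as well.
\item[(M2)] A geometric fibre of $\pi$ is nonempty and integral over a scheme of finite type over the ground field. So it is Jacobson, and its closed points are its rational points.
\item[(M3)] If $A \to B$ is any homomorphism of aic rings, then there is a model $T'$ of $B$ with an $A$-morphism $T' \to T$. If $A \to B$ is injective, this morphism is dominant.
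\end{enumerate}
To see (M3), use (M2) to lift $\Spec(\Frac B) \to \Spec A$ to $T$. Let $T'$ be the normalization of the closure of the resulting point in $(T_0)_B$. The morphism $T' \to T_0$ lifts to $T$, because it does so generically, $T'$ is normal and $T \to T_0$ is integral.

\begin{proposition}[Descent] \label{prop:descent}
Let $\pi : T \to \Spec A$ be a model, and let $K$ be a complex on an $A$-scheme $X$. Then the geometric fibres of $\pi$ are connected, and $K \to R\pi_*K_T$ is an isomorphism. If $K_T$ is ULA over $T$, then $K$ is ULA over $A$.
\end{proposition}
\begin{proof}
On an aic scheme, a constant sheaf $C$ of $\Lambda$-modules is saturated, because the generic fibre of each strict localization is the spectrum of an algebraically closed field. Hence $R\pi_*C = C$. By (M1), each geometric fibre of $\pi$ then has the cohomology of a point for all constant coefficients, and in particular it is connected. A second application of (M1) shows that $K \to R\pi_*K_T$ is an isomorphism on stalks.

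Now suppose that $K_T$ is ULA. Let $B$ be an aic local ring over $A$, and choose $\pi' : T' \to \Spec B$ as in (M3). The complex $K_{T'}$ is saturated by Lemma \ref{lmm:saturated}(2). Since $R\pi'_* J_{T'} = J_B$, the complex $K_B \simeq R\pi'_*K_{T'}$ is saturated too. So $K$ is ULA by Lemma \ref{lmm:saturated}(3).
\end{proof}

The next proposition is a variant of Orgogozo's theorem \cite[Th\'eor\`emes 2.1 and 8.1]{orgogozo}. We derive the form we need from Theorem \ref{thm:HS}.

\begin{proposition}[Extension] \label{prop:extension}
Let $A$ be an aic ring with fraction field $F$, and let $P$ be a constructible complex of $\FF_\ell$-vector spaces on $\Aff^d_F$, with $\ell \mid n$. Then there is a model $T$ of $A$ such that $J_T(P)$ is constructible and ULA. Every model dominating $T$ has the same property.
\end{proposition}
\begin{proof}
Let $V$ be a valuation ring of $F$ containing $A$. By Theorem \ref{thm:HS}(1) and (2), there is a finitely generated $A$-subalgebra $B \subseteq V$ such that $P$ extends to a constructible ULA complex over $B$. The space of all such $V$ is quasi-compact \cite[Theorem 10.5]{matsumura}. So we can choose finitely many of these subalgebras $B_1,\dots,B_m$ such that every $V$ contains one of them. Let $u_1,\dots,u_r$ be a list that includes generators for each $B_i$, and let $T$ be the normalization of the closure of $(u_1,\dots,u_r)$ in $(\PP^1_A)^r$.

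For $y \in T$, take a valuation ring $V$ of $F$ dominating $\Ocal_{T,y}$, and take $B_i \subseteq V$. If a generator $u_h$ of $B_i$ did not lie in $\Ocal_{T,y}$, then $u_h^{-1}$ would lie in the maximal ideal of $\Ocal_{T,y}$, contradicting $u_h \in V$. So $B_i \subseteq \Ocal_{T,y}$, and a neighbourhood of $y$ maps to $\Spec B_i$. Over this neighbourhood $P$ has a constructible ULA extension, which equals $J_T(P)$ by Lemma \ref{lmm:saturated}(2). The last assertion follows from the same lemma.
\end{proof}

\section{Perverse sheaves and affine schemes}

We recall some facts about the perverse t-structure on constructible complexes of $\Lambda$-modules, on a scheme of finite type over an algebraically closed field \cite[\S\S 4.0, 4.1, 4.3]{bbd}. We write $\pD$ for the class of constructible complexes $M$ with $\dim \operatorname{supp} \mathcal{H}^q(M) \leq -q$ for all $q$. \textbf{Artin's vanishing theorem} says that $H^q(U,M) = 0$ for $q > 0$ if $U$ is affine and $M$ is in $\pD$.

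Perverse sheaves have finite length. The simple ones are intermediate extensions of irreducible local systems, so each of them is a perverse sheaf of $\FF_\ell$-vector spaces for some prime $\ell \mid n$. Moreover, the groups of morphisms are finite. It follows that a perverse sheaf has finitely many simple subobjects. By induction on the length, it has \emph{finitely many subobjects}.

The following lemma combines Artin's theorem with henselization. This combination is familiar from work on Artin vanishing in rigid geometry, see \cite{hansen} and \cite{bhatt-mathew}.

\begin{lemma} \label{lmm:vanishing}
Let $B$ be an aic ring with fraction field $F$, and let $G$ be a saturated complex on $\Aff^d_B$ with $G_F$ in $\pD$. Let $W$ be an affine scheme \'etale over $\Aff^d_B$, and let $Z \subseteq W$ be any closed subscheme. Then $H^q(Z,G) = 0$ for $q > 0$.
\end{lemma}
\begin{proof}
For a henselian pair $(R,I)$, a torsion sheaf on $\Spec R$ has the same cohomology as its restriction to $\Spec R/I$, by a theorem of Gabber \cite{gabber}. The henselization of $W$ along $Z$ is a cofiltered limit of affine \'etale $W$-schemes $W_\alpha$. Using that $G$ is saturated, we find
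\begin{equation*}
H^q(Z,G) \simeq \varinjlim H^q(W_\alpha,G) \simeq \varinjlim H^q((W_\alpha)_F,G_F).
\end{equation*}
For $q>0$ each term on the right is zero by Artin's theorem.
\end{proof}

The statement of the next proposition is not new. It is a form of Gabber's affine Lefschetz theorem \cite[Expos\'e XV]{ilo}; compare also the relative Artin vanishing in \cite{hansen-scholze}. We give a direct proof, which glues two copies of the base inside a larger aic scheme.

\begin{proposition}[Lifting] \label{prop:lifting}
Let $V$ be an aic valuation ring with fraction field $F$ and residue field $k$. Let $G$ be a ULA complex on $\Aff^d_V$ with $G_F$ in $\pD$, and let $W$ be an affine scheme \'etale over $\Aff^d_V$. Then $H^0(W,G) \to H^0(W_k,G)$ is surjective.
\end{proposition}
\begin{proof}
Take $c \in H^0(W_k,G)$. The maximal ideal $\mfrak$ of $V$ is a filtered union of principal ideals. So $c$ is the restriction of a class $c' \in H^0(W_{V/a},G)$, for some $a \in \mfrak$.

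Let $R$ be the henselization of the polynomial ring $V[w]$ at $(\mfrak,w)$. It is a normal local domain. Its integral closure $B$ in an algebraic closure of $\Frac R$ is an aic local ring with residue field $k$. Since $V$ is henselian, the substitutions $w \mapsto 0$ and $w \mapsto a$ define $V$-algebra homomorphisms $R \to V$. Since $V$ is aic, these extend to
\begin{equation*}
\sigma_1,\sigma_2 : B \longrightarrow V.
\end{equation*}
The two composites $B \to V \to k$ are equal. Indeed, both are $V$-algebra homomorphisms whose kernel is the maximal ideal of $B$.

Let $D_1$ and $D_2$ be the closed subschemes of $W_B$ given by $w = 0$ and $w = a$. The complex $G_B$ is saturated by Lemma \ref{lmm:saturated}(2), and its generic fibre is in $\pD$. So $H^1(D_1 \cup D_2,G) = 0$ by Lemma \ref{lmm:vanishing}. The Mayer--Vietoris sequence now shows that
\begin{equation*}
H^0(D_1,G) \oplus H^0(D_2,G) \longrightarrow H^0(D_1 \cap D_2,G)
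\end{equation*}
is surjective. The projection $W_B \to W$ maps $D_1 \cap D_2$ into $W_{V/a}$. We can therefore write the pullback of $c'$ to $D_1 \cap D_2$ as the difference of the restrictions of classes $c_1 \in H^0(D_1,G)$ and $c_2 \in H^0(D_2,G)$.

Each $\sigma_i$ induces a $W$-morphism $s_i : W \to D_i$. On $W_k$, the morphisms $s_1$ and $s_2$ restrict to one and the same $W$-morphism $W_k \to D_1 \cap D_2$. It follows that the class $s_1^*c_1 - s_2^*c_2 \in H^0(W,G)$ restricts to $c$.
\end{proof}

We also need a converse to Artin's theorem, compare \cite[4.1.6]{bbd}.

\begin{lemma} \label{lmm:detection}
Let $k$ be an algebraically closed field. Let $N$ be a constructible complex and $Q$ a perverse sheaf on $\Aff^d_k$, and let $U$ range over the affine schemes \'etale over $\Aff^d_k$.
\begin{enumerate}
\item If $H^0(U,Q) = 0$ for all $U$, then $Q = 0$.
\item If $H^q(U,N) = 0$ for all $U$ and all $q > 0$, then $N$ is in $\pD$.
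\item If $N$ is in $\pD$ and a morphism $N \to Q$ is surjective on $H^0(U,-)$ for all $U$, then $\pH^0(N) \to Q$ is an epimorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $Q \neq 0$. Working near a general point of its support, we find a $U$ on which $Q \simeq i_*C[e]$. Here $i : Z \to U$ is a smooth connected closed subscheme of dimension $e$, and $C$ is a nonzero finite constant sheaf. The colimit of $H^0(U',Q)$, over the affine opens $U' \subseteq U$ that meet $Z$, is the Galois cohomology group $H^e(k(Z),C)$. This group is nonzero. Indeed, $C$ has a direct summand $\ZZ/m$ with $m > 1$, and the cup product of the Kummer classes of local coordinates at a closed point of $Z$ has iterated residue a generator of $\ZZ/m$.

(2) Let $q$ be maximal with $\pH^q(N) \neq 0$. By Artin's theorem, $H^q(U,N)$ surjects onto $H^0(U,\pH^q(N))$. So $q \leq 0$ by (1).

(3) Let $Q'$ be the cokernel. By Artin's theorem, $H^0(U,Q) \to H^0(U,Q')$ is surjective. Its composite with the surjection from $H^0(U,N)$ is zero, so $Q' = 0$ by (1).
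\end{proof}

\section{Jacobson fibres and nearby cycles}

Up to and including Theorem \ref{thm:constant}, let $A$ be an aic local ring with fraction field $F$ and residue field $k$, and let $X = \Aff^d_A$. For a model $T$ of $A$, we write $Y = T_k$ for the closed fibre and $p : X_Y \to X_k$ for the projection. By (M2) and Proposition \ref{prop:descent}, $Y$ is a connected Jacobson scheme whose set of closed points is $Y(k)$.

For a complex $M$ on $X_F$ we have $J_A(M) = R\pi_*J_T(M)$. Base change (M1) then gives
\begin{equation} \label{eq:beck-chevalley}
\Psi_A(M) \simeq Rp_*\bigl(J_T(M)_Y\bigr).
\end{equation}
The natural map $J_A(M)_T \to J_T(M)$ restricts on $X_Y$ to a map
\begin{equation*}
\beta_M : p^*\Psi_A(M) \longrightarrow J_T(M)_Y,
\end{equation*}
which corresponds under \eqref{eq:beck-chevalley} to the counit of $p^* \dashv Rp_*$. We want to show that $\beta_M$ is an isomorphism when $\Psi_A(M)$ is constructible. We begin with its fibres over closed points.

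\begin{proposition}[Passage to closed points] \label{prop:stability}
Let $M$ be in $\pD$ on $X_F$, and let $U$ be an affine scheme \'etale over $X_k$.
\begin{enumerate}
\item We have $H^q(U,\Psi_A(M)) = 0$ for $q > 0$.
\item If $J_T(M)$ is ULA and $y \in Y(k)$, then $\beta_M$ induces a surjection
\begin{equation*}
H^0(U,\Psi_A(M)) \longrightarrow H^0(U,J_T(M)_y).
\end{equation*}
\end{enumerate}
\end{proposition}
\begin{proof}
There is an affine scheme $W$, \'etale over $X$, with $W_k = U$ \cite[Tag 04D1]{stacks}. So (1) is a case of Lemma \ref{lmm:vanishing}.

For (2), choose a valuation ring $V$ of $F$ that dominates $\Ocal_{T,y}$ and has residue field $k$ \cite[Theorem 5.21]{atiyah-macdonald}. Put $G = J_T(M)_V$. This complex is ULA, hence saturated, and the closed fibre of $W_V$ is $U$. The map $J_A(M)_T \to J_T(M)$ gives a commutative diagram
\begin{equation*}
\begin{tikzcd}
H^0(W,J_A(M)) \ar[r] \ar[d] & H^0(W_V,G) \ar[d] \\
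H^0(U,\Psi_A(M)) \ar[r] & H^0(U,J_T(M)_y).
\end{tikzcd}
\end{equation*}
The top arrow is bijective, because both groups restrict isomorphically to $H^0(W_F,M)$. The right arrow is surjective by Proposition \ref{prop:lifting}. So the bottom arrow is surjective.
\end{proof}

The Jacobson property enters through the following lemma.

\begin{lemma} \label{lmm:jacobson}
Work with coefficients in $\FF_\ell$. Let $Q$ be a perverse sheaf on $X_k$, and let $G$ be a constructible complex on $X_Y$ that is ULA and relatively perverse over $Y$. Suppose that $\alpha : p^*Q \to G$ is an epimorphism of perverse sheaves on the fibre over each closed point of $Y$. Then $G \simeq p^*(Q/R)$ for some subobject $R \subseteq Q$.
\end{lemma}
\begin{proof}
We work in the abelian category of relatively perverse constructible complexes on $X_Y$. By Theorem \ref{thm:HS}(3), restriction to a geometric fibre is exact. Further, kernels and cokernels of morphisms between ULA objects are ULA, since they are obtained by truncating the cone. The pullback under $p$ of a perverse sheaf is a ULA object, by Deligne's theorem.

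For a ULA object $H$, let $Z(H)$ be the set of points of $Y$ over which the fibre of $H$ is zero. This set is constructible, by Chevalley's theorem applied to the support of $H$. It is stable under specialization, because \eqref{eq:milnor} is an isomorphism for $H$. So $Z(H)$ is closed.

For a subobject $R \subseteq Q$, consider the three ULA objects
\begin{equation*}
H_1 = \coker \alpha, \qquad H_2 = \im(p^*R \to G), \qquad H_3 = \im\bigl(\ker\alpha \to p^*(Q/R)\bigr),
\end{equation*}
and the closed set $Y_R = Z(H_1) \cap Z(H_2) \cap Z(H_3)$. A geometric point $y$ lands in $Y_R$ exactly when $\alpha_y$ is an epimorphism with kernel $R_y$. Extension of the ground field is exact and faithful on perverse sheaves, so $R_y$ determines $R$. The sets $Y_R$ are therefore pairwise disjoint.

A closed point $y$ has residue field $k$, so $\ker \alpha_y$ is a subobject of $Q$ itself. By hypothesis, $y$ then lies in one of the sets $Y_R$. There are finitely many $R$, so the union of the $Y_R$ is a closed set containing all closed points. Since $Y$ is Jacobson, this union is $Y$. Since $Y$ is connected, we get $Y = Y_R$ for a single $R$. For this $R$ the objects $H_1$, $H_2$, $H_3$ vanish, so $\alpha$ induces an isomorphism $p^*(Q/R) \simeq G$.
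\end{proof}

By the \textbf{constituents} of a constructible complex $M$ on $X_F$ we mean the Jordan--H\"older factors of its perverse cohomology sheaves. A model $T$ is \textbf{adapted} to $M$ if $J_T(P)$ is constructible and ULA for every constituent $P$. In that case $J_T(M)$ is constructible and ULA as well. Adapted models exist by Proposition \ref{prop:extension}. The definition and these two facts do not require $A$ to be local.

\begin{theorem} \label{thm:constant}
Let $M$ be a constructible complex on $X_F$ and let $T$ be a model adapted to $M$. If $\Psi_A(M)$ is constructible, then $\beta_M$ is an isomorphism.
\end{theorem}
\begin{proof}
We use induction on the number of constituents of $M$, counted with multiplicity. There is nothing to prove if $M = 0$. Otherwise we can assume, after a shift, that $M$ is in $\pD$ and $\pH^0(M) \neq 0$. Choose a simple quotient $P$ of $\pH^0(M)$, and form the distinguished triangle
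\begin{equation*}
M' \longrightarrow M \longrightarrow P \longrightarrow M'[1].
\end{equation*}
Then $M'$ is in $\pD$, and its constituents are those of $M$ with one copy of $P$ removed. In particular, $T$ is adapted to $M'$.

We regard $P$ as a perverse sheaf of $\FF_\ell$-vector spaces. The truncations of $J_T(P)$ in relative perverse degrees $<0$ and $>0$ are ULA with zero generic fibre. They are saturated, so they vanish. Thus $G = J_T(P)_Y$ is constructible, ULA and relatively perverse over $Y$.

Put $N = \Psi_A(M)$. It is constructible by hypothesis, so it is in $\pD$ by Proposition \ref{prop:stability}(1) and Lemma \ref{lmm:detection}(2). For $y \in Y(k)$ and $U$ affine and \'etale over $X_k$, consider the maps
\begin{equation} \label{eq:surjections}
H^0(U,N) \longrightarrow H^0(U,\Psi_A(P)) \longrightarrow H^0(U,G_y).
\end{equation}
The first is surjective by Proposition \ref{prop:stability}(1) applied to $M'$. The second is surjective by Proposition \ref{prop:stability}(2) applied to $P$.

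Next we replace $N$ by a complex of $\FF_\ell$-vector spaces. By adjunction, $N \to \Psi_A(P)$ factors through an $\FF_\ell$-linear map $N \otimes^L_\Lambda \FF_\ell \to \Psi_A(P)$. The source may be unbounded below. Its $q$th cohomology sheaf is constructible, with support contained in $\bigcup_{i \geq q} \operatorname{supp} \mathcal{H}^i(N)$, which has dimension at most $-q$. Since $\Psi_A(P)$ is bounded below, the map factors further through an ordinary truncation
\begin{equation*}
N_1 = \tau^{\geq -b}(N \otimes^L_\Lambda \FF_\ell), \qquad b \gg 0,
\end{equation*}
and $N_1$ is in $\pD$.

Put $Q = \pH^0(N_1)$. The functor $p^*$ is t-exact and $G$ is relatively perverse. So the composite $p^*N_1 \to p^*\Psi_A(P) \to G$ factors through a morphism
\begin{equation*}
\alpha : p^*Q \longrightarrow G.
\end{equation*}
The surjection \eqref{eq:surjections} factors through $H^0(U,N_1)$. By Lemma \ref{lmm:detection}(3), $\alpha_y$ is then an epimorphism for each $y \in Y(k)$. Lemma \ref{lmm:jacobson} now gives $G \simeq p^*Q'$ for a perverse sheaf $Q'$ on $X_k$.

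The unit $Q' \to Rp_*p^*Q'$ is an isomorphism, by Proposition \ref{prop:descent} for the $A$-scheme $X_k$. Together with \eqref{eq:beck-chevalley}, this shows that $\Psi_A(P) \simeq Q'$ is constructible. By the triangle identity, it also shows that the counit $\beta_P$ is an isomorphism. Since $\Psi_A(M)$ and $\Psi_A(P)$ are constructible, so is $\Psi_A(M')$. Hence $\beta_{M'}$ is an isomorphism by induction, and therefore so is $\beta_M$.
\end{proof}

\begin{theorem} \label{thm:extension-ULA}
Let $S$ be an aic scheme with generic point $\eta$, let $X$ be locally of finite type over $S$, and let $M$ be a constructible complex on $X_\eta$. Then $J_S(M)$ is ULA if and only if it is fibrewise constructible.
\end{theorem}
\begin{proof}
We can assume that $S = \Spec A$ and $X = \Aff^d_A$. Put $K = J_A(M)$, and take a model $T$ adapted to $M$.

Suppose that $K$ is fibrewise constructible. For a prime $\qfrak$ of $A$, the fibre of $K$ over $\qfrak$ is $\Psi_{A_\qfrak}(M)$, and $T_{A_\qfrak}$ is an adapted model of $A_\qfrak$. By Theorem \ref{thm:constant}, the map $K_T \to J_T(M)$ is an isomorphism over $\qfrak$. This holds for every $\qfrak$, so $K_T \simeq J_T(M)$ is ULA. Then $K$ is ULA by Proposition \ref{prop:descent}.

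Conversely, if $K$ is ULA, then $K_T$ is saturated. So $K_T \simeq J_T(M)$ is constructible. By (M2), every geometric fibre of $K$ is also a fibre of $K_T$.
\end{proof}

The same argument shows that constructibility is the only obstruction to base change for the cohomology of Milnor fibres.

\begin{corollary} \label{cor:base-change}
Let $A$ be an aic local ring, let $X$ be locally of finite type over $A$, and let $M$ be a constructible complex on the generic fibre. Then the following are equivalent:
\begin{enumerate}
\item $\Psi_A(M)$ is constructible;
\item for every injective local homomorphism $A \to B$ to an aic local ring with residue field $k'$, the natural map $\Psi_A(M)_{k'} \to \Psi_B(M_{\Frac B})$ is an isomorphism.
\end{enumerate}
\end{corollary}
\begin{proof}
Again assume that $X = \Aff^d_A$, put $K = J_A(M)$ and take an adapted model $T$. Suppose that (1) holds, and choose $\pi' : T' \to \Spec B$ as in (M3). The complex $J_T(M)_{T'}$ is saturated, so it equals $J_{T'}(M_{\Frac B})$. By Theorem \ref{thm:constant}, the map $K_{T'} \to J_{T'}(M_{\Frac B})$ is therefore an isomorphism over the closed point of $\Spec B$. Applying $R\pi'_*$, and using (M1) and Proposition \ref{prop:descent}, we find that the same is true of $K_B \to J_B(M_{\Frac B})$. This proves (2).

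If (2) holds, take $B = \Ocal_{T,y}$ for a closed point $y$ of the closed fibre. Then $\Psi_A(M) \simeq J_T(M)_y$, which is constructible.
\end{proof}

\section{A weaker property: \texorpdfstring{$\eta$}{eta}-acyclicity}

By a generic point of a scheme we mean the generic point of an irreducible component. The morphism $S_{(s)} \to S$ is flat with zero-dimensional fibres. So the generic points of $S_{(s)}$ are exactly the points that lie over generic points of $S$.

\begin{definition}
A complex $K$ on an $S$-scheme $X$ is \textbf{$\eta$-acyclic} if \eqref{eq:milnor} is an isomorphism for all $x$, and for all $t$ lying over a generic point of $S_{(s)}$.
\end{definition}

\begin{theorem} \label{thm:main}
Let $S$ be any scheme on which $n$ is invertible, let $f : X \to S$ be locally of finite type, and let $K$ be a fibrewise constructible complex on $X$. Then the following are equivalent:
\begin{enumerate}
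\item $K$ is universally locally acyclic;
\item $K$ is locally acyclic;
\item $K$ is $\eta$-acyclic.
\end{enumerate}
\end{theorem}
\begin{proof}
Only $(3) \Rightarrow (1)$ needs proof. Let $B$ be an aic local ring over $S$. By Lemma \ref{lmm:saturated}(3), we have to show that $K_B$ is saturated.

Since $B$ is strictly henselian, $\Spec B \to S$ factors through a strict localization $S_{(s)} = \Spec R$. Choose a minimal prime $\pfrak$ of $R$ inside the kernel of $R \to B$. Let $A$ be the integral closure of $R/\pfrak$ in an algebraic closure of its fraction field. Then $A$ is aic, and $R/\pfrak \to B$ extends to a homomorphism $A \to B$.

We claim that $K_A$ is saturated. Let $\qfrak$ be a prime of $A$, and let $s'$ be the geometric point of $S$ given by its residue field. The ring $A_\qfrak$ is its own strict henselization, and $A$ is integral over $R$. It follows that $\Spec A_\qfrak \to S_{(s')}$ is integral. The generic point of $\Spec A_\qfrak$ lies over a generic point of $S$, hence over a generic point of $S_{(s')}$. By (3) and Lemma \ref{lmm:saturated}(1), the map $K_A \to J_A(K_{\Frac A})$ is an isomorphism on the fibre over $\qfrak$. This proves the claim.

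So $J_A(K_{\Frac A}) \simeq K_A$ is fibrewise constructible. By Theorem \ref{thm:extension-ULA}, it is ULA over $A$. Its pullback $K_B$ is then saturated by Lemma \ref{lmm:saturated}(2).
\end{proof}

Taking $K = \Lambda$, we obtain:

\begin{corollary}
A locally acyclic morphism that is locally of finite type is universally locally acyclic.
\end{corollary}

Deligne's vanishing cycles over a general base are defined using the \textbf{Milnor tubes} $X_{(x)} \times_{S_{(s)}} S_{(t)}$ in place of the Milnor fibres, see \cite{orgogozo}. They are zero precisely when the hypothesis of the following corollary holds.

\begin{corollary} \label{cor:tubes}
Let $f$ and $K$ be as in Theorem \ref{thm:main}. If $K_x \to R\Gamma(X_{(x)} \times_{S_{(s)}} S_{(t)},K)$ is an isomorphism for all $x$ and $t$, then $K$ is ULA.
\end{corollary}
\begin{proof}
If $t$ lies over a generic point, then $t \to S_{(t)}$ is a universal homeomorphism. The tube and the fibre then have the same cohomology, so $K$ is $\eta$-acyclic.
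\end{proof}

\begin{remark}
Conditions (ii) and (iii) of \cite[Theorem 1.6]{hansen-scholze} characterize dualizability in terms of Milnor tubes and Milnor fibres, and both are imposed after every base change. For finite coefficient rings, Theorem \ref{thm:main} and Corollary \ref{cor:tubes} show that it is enough to impose either of them over $S$ itself.
\end{remark}

\section{Counterexamples without finiteness} \label{sec:counterexamples}

Let $F$ be an algebraic closure of $\CC(a,b)$. Extend the order of vanishing at the origin to a valuation on $F$, with valuation ring $V$ and maximal ideal $\mfrak$. Then $V$ has rank one. Its residue field $L$ is an algebraic closure of $\CC(\bar{u})$, where $\bar{u}$ is the class of $u = b/a$, which is transcendental over $\CC$. We consider the subring
\begin{equation*}
A = \CC + \mfrak \subset V.
\end{equation*}
It is local with residue field $\CC$ and fraction field $F$. It is normal because $\CC$ is algebraically closed in $L$, so it is aic. If $c \in \mfrak$ is nonzero, then every element of $\mfrak$ has a power in $c\mfrak \subseteq cA$. So the only primes of $A$ are $0$ and $\mfrak$.

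The map \eqref{eq:milnor} is always an isomorphism when $t$ lies over the closed point of $S_{(s)}$, since the Milnor fibre is then strictly local. As a result, a complex over $A$ is locally acyclic if and only if it is saturated.

\begin{example} \label{ex:two-points}
Neither hypothesis of Theorem \ref{thm:main} can be dropped.
\begin{enumerate}
\item Let $\delta_u$ be the skyscraper sheaf with stalk $\Lambda$ at the point $u$ of $\Aff^1_F$. The complex $K = J_A(\delta_u)$ on $\Aff^1_A$ is saturated, so it is locally acyclic. If it were ULA, then $K_V$ would be $J_V(\delta_u)$, the constant sheaf on the section $u$. So $K_L$ would be supported exactly at $\bar{u}$. But $K_L$ is pulled back from $\Aff^1_\CC$, so its support is stable under $\operatorname{Aut}(L/\CC)$, and this group moves $\bar{u}$. Hence $K$ is not ULA.
\item The morphism $Z = \Spec V \to \Spec A$ is locally acyclic, because $V$ is aic and the generic fibre is $\Spec F$. Now consider the base change $Z_V = \Spec(V \otimes_A V)$. Its generic fibre is again $\Spec F$ and lies on the diagonal, which is closed. Its closed fibre $\Spec(L \otimes_\CC L)$ has a geometric point $z$ off the diagonal. At $z$ the Milnor fibre over the generic point is empty, so $Z_V \to \Spec V$ is not locally acyclic.
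\end{enumerate}
\end{example}

The second example can be transported to a smooth base.

\begin{theorem}
There is an affine scheme $X$ with a morphism $X \to \Aff^2_\CC$ that is locally acyclic but not universally locally acyclic.
\end{theorem}
\begin{proof}
We first construct a sheaf with these two properties. Let $X_1$ be the strict localization of $\Spec A[w]$ at the $L$-valued point $w = \bar{u}$. This point lies over the generic point of the closed fibre. So the closed fibre of $X_1 \to \Spec A$ is the single point $\Spec L$. The homomorphism $A[w] \to V$, $w \mapsto u$, extends to a local homomorphism $\Ocal(X_1) \to V$ inducing the identity on $L$. Its image contains $\mfrak$, so it is surjective. In this way $Z = \Spec V$ becomes a closed subscheme of $X_1$. We put
\begin{equation*}
K = \ker(\Lambda_{X_1} \to \Lambda_Z).
\end{equation*}
This sheaf vanishes on the closed fibre. By local acyclicity of smooth morphisms \cite[XV 2.1]{sga4}, the sheaf $\Lambda_{X_1}$ is ULA over $A$. So Example \ref{ex:two-points}(2) shows that $K$ is saturated and that $K_V$ fails to be saturated at $z$. In other words,
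\begin{equation} \label{eq:counterexample}
R\Gamma((X_1)_F,K) = 0 \qquad \text{and} \qquad R\Gamma(\Omega_0,K) \neq 0,
\end{equation}
where $\Omega_0$ is the Milnor fibre of $X_1 \times_A \Spec V \to \Spec V$ at $z$ over the generic point.

Put $S = \Spec \CC[a,b]$. The morphism $\Spec A \to S$ sends the generic point to the generic point, and the closed point to the origin. We claim that $K$ is locally acyclic over $S$. At points of $(X_1)_F$ there is nothing to check, because $S_{(s)}$ is then a single point. So let $x$ be the closed point of $X_1$, where $K_x = 0$. If $t$ does not lie over the generic point of $S$, then $K$ vanishes on the Milnor fibre. If it does, the Milnor fibre is $(X_1)_F \times_E t$, where $E \subset F$ is the function field of $S_{(s)}$. Since $F$ is algebraically closed, this is a cofiltered limit of finite disjoint unions of copies of $(X_1)_F$. Its cohomology with coefficients in $K$ vanishes by \eqref{eq:counterexample}, and the claim follows.

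Now let $\Omega$ be the Milnor fibre of $X_1 \times_S \Spec V \to \Spec V$ at $z$ over the generic point. It maps to
\begin{equation*}
\Spec(A \otimes_{\CC[a,b]} F) = \Spec(F \otimes_{\CC(a,b)} F),
\end{equation*}
which is a profinite set of copies of $\Spec F$. The fibre over the diagonal point is $\Omega_0$. So $\Omega_0$ is a filtered intersection of open and closed subschemes of $\Omega$, and $H^*(\Omega,K) \to H^*(\Omega_0,K)$ is surjective. By \eqref{eq:counterexample} we get $R\Gamma(\Omega,K) \neq 0$, whereas $K_z = 0$. Thus $K$ is not ULA over $S$.

It remains to pass to constant coefficients. Embed $Z$ as a closed subscheme of an affine space $X_0$ over $S$, of infinite dimension. The morphism $X_0 \to S$ is ULA, because it is a cofiltered limit of smooth affine morphisms and \eqref{eq:milnor} is compatible with such limits. Define
\begin{equation*}
X = \Spec\bigl(\Ocal(X_0) \times_V \Ocal(X_1)\bigr).
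\end{equation*}
This is the union of the closed subschemes $X_0$ and $X_1$, which meet in $Z$. On $X$ we therefore have an exact sequence
\begin{equation*}
0 \longrightarrow K \longrightarrow \Lambda_X \longrightarrow \Lambda_{X_0} \longrightarrow 0.
\end{equation*}
The last term is ULA over $S$, and the first is locally acyclic but not ULA. So $\Lambda_X$ is locally acyclic but not ULA.
\end{proof}

\begin{remark}
The scheme $X$ constructed here is not Noetherian. We do not know whether a locally acyclic morphism between Noetherian schemes, not locally of finite type, is always universally locally acyclic.
\end{remark}

\end{document}
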